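\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CalL}{\mathcal L}
\newcommand{\CalN}{\mathcal N}
\newcommand{\CalP}{\mathcal P}
\newcommand{\CalE}{\mathcal E}
\newcommand{\CalS}{\mathcal S}
\newcommand{\One}{\mathbf 1}
\newcommand{\ed}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vint}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
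\newcommand{\Ni}{\noindent}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1:}}

\title[Non-uniqueness without vacuum]{Non-uniqueness for the Landau--Coulomb Equation\\ with Critical Data and without Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the inhomogeneous Landau--Coulomb equation can have a continuum of solutions with the same strictly positive initial datum in the critical space $L^\infty_xL^{3/2}_v$. The solutions are smooth for positive times and lie above a Maxwellian. Their diffusion matrix and their mass, energy and entropy densities are bounded, and they satisfy the local conservation laws and the entropy identity. Such data are dense, which proves the Landau--Coulomb case of the non-uniqueness conjectured by Gismondi, Golding and Novack for renormalized solutions. Near a Maxwellian the solutions are global. The proof constructs a self-similar chain of particle beams that transmits a choice from arbitrarily small scales to a fixed scale.
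\end{abstract}
\maketitle

\section{Introduction}
A basic question about a nonlinear kinetic equation is how large a class of solutions can be before the initial datum stops determining the evolution. We study it for the Landau--Coulomb equation
\begin{equation}\label{eq:L}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\big(A[f]\nabla_vf-f\nabla_va[f]\big)=A[f]:\nabla_v^2f+f^2
\end{equation}
on $\T^3\times\R^3$, where
\[
A[f]=\frac1{8\pi|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big)*_vf,\qquad a[f]=\tr A[f]=\frac1{4\pi|v|}*_vf .
\]
It is natural to hope that uniqueness holds as soon as the equation is locally uniformly elliptic in $v$ and the hydrodynamic quantities are under control. We prove that this is false. In informal terms, our results are the following.

\begin{thm}
\Ni (a) Any smooth datum with Gaussian upper and lower bounds can be changed near one point of phase space, by adding a nonnegative function in $L^\infty_xL^{3/2}_v$, so that \eqref{eq:L} has a continuum of solutions. For any given $p<3/2$, the change can be made arbitrarily small in $L^\infty_xL^p_v$.

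\medskip
\Ni (b) These solutions belong to $L^\infty_{t,x}L^{3/2}_v$, are smooth for $t>0$, and lie above a Maxwellian. The matrix $A[f]$ and the mass, energy and entropy densities are bounded. The local conservation laws and the entropy identity hold.

\medskip
\Ni (c) Renormalized solutions are not unique for a dense set of initial data. Arbitrarily close to a Maxwellian there are data with a continuum of global solutions, all of which converge to that Maxwellian.
\end{thm}

See Theorems~\ref{thm:main} and~\ref{thm:global} for the precise statements. The exponent $3/2$ is critical in the following sense. Among the scaling symmetries of \eqref{eq:L}, only $f\mapsto r^2f(r^2t,r^3x,rv)$ preserves the size of $A[f]$, and it preserves the norm of $L^\infty_xL^p_v$ exactly when $p=3/2$.

\smallskip
Uniqueness for large data has been established under progressively weaker continuity assumptions. Henderson, Snelson and Tarfulea \cite{HST2020} treated H\"older data, and Henderson and Wang \cite{HW} allowed a logarithmic modulus in $v$. Alonso, Gualdani and Sun \cite{AGS} asked for the largest spaces in which uniqueness holds. For \eqref{eq:L} with an added viscosity, they proved uniqueness of solutions in a weighted space $L^\infty_{t,x}(L^1_v\cap L^4_v)$ that are either continuous or small. Wang \cite{Wang} then proved uniqueness for \eqref{eq:L} itself among uniformly continuous solutions with polynomial decay, provided one of them has a nondegenerate diffusion matrix.

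At the other end of the scale are the renormalized solutions of \cite{DL,Lions,Villani}. Gismondi, Golding and Novack \cite{GGN} constructed rough stationary solutions of an isotropic model by Nash iteration. They conjectured that renormalized solutions of the inhomogeneous Landau and Boltzmann equations are not unique for a dense class of data. For the hard-sphere Boltzmann equation, a datum with two renormalized solutions is constructed in \cite{OAI}. Part (c) proves the conjectured non-uniqueness for \eqref{eq:L}. Our examples do not rely on any weakness of the renormalized formulation: they have no defect measure, and each is a limit of smooth solutions of the unmodified equation.

\smallskip
We now describe the idea. The datum is a smooth background plus a sequence of rescaled copies of two beams, which we call the \emph{lens} and the \emph{fan}. The $n$-th copy acts at times of order $4^{-n}$. Each beam has sharp edges, and the next beam passes just outside them. If a beam has not been disturbed, the next one misses it and is not disturbed either. If a beam has been scattered, it leaks across its edges and scatters the next one. Both alternatives are consistent along the whole chain. Since the chain has no first element, the datum cannot choose between them. The general plan of transmitting a choice from infinitely small scales is that of Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations.

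The difficulty is that each beam must scatter its successor more strongly than the successor scatters itself, although the masses grow along the chain. This is achieved by focusing. The lens concentrates for a short time on an array of thin rods. The fan, which is much heavier, is aimed along these rods and is dilute elsewhere. It later converges onto a family of moving lines, next to which the following lens is placed.

The presence of the background creates a second difficulty. To compete with it, the $n$-th copy must have height of order $4^n$. The term $f^2$ would then spoil the maximum principle in a time of order $4^{-n}$. We control each beam after it has acted by a barrier that decays at almost the rate of the Kolmogorov kernel, even though $A[f]$ is very large on parts of phase space.

\smallskip
We close with some remarks on scope. Our data are unbounded, so the results do not conflict with the uniqueness of bounded solutions expected in \cite{AGS}, and we make no claim for $p>3/2$. We do not address the Boltzmann equation, or the steady solutions also conjectured in \cite{GGN}. Dependence on $x$ is essential to the construction. For the homogeneous equation, uniqueness is known in $L^1_tL^\infty_v$ \cite{Fournier} and for data in a weighted $H^{-1/2}$ space \cite{HJL}, which covers the exponent $3/2$. Below that exponent the homogeneous problem remains open.

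\subsection{Notation}
We write $\nabla=\nabla_v$ and $\vint v=(1+|v|^2)^{1/2}$. A function $g_0\in C^\infty(\T^3\times\R^3)$ is \emph{admissible} if
\[
g_0\ge ce^{-C|v|^2},\qquad |\partial^\alpha_{x,v}g_0|\le C_\alpha e^{-c|v|^2}\quad\text{for all }\alpha .
\]
One admissible $g_0$ is fixed throughout. Positive constants $c,C$ depend only on $g_0$, and $c_\lambda,C_\lambda$ may also depend on a large parameter $\lambda$. We write $\alpha\approx\beta$ for $c\beta\le\alpha\le C\beta$.

A point $(t,x,v)$ determines the \emph{line} $X(t')=x+(t'-t)v$. A function of lines is thus a solution of the free transport equation. The \emph{slice} of a set of lines at $(t,x)$ is the set of velocities of its members that pass through $(t,x)$.

\section{Properties of the linear equation and technical lemmas}\label{sec:lemmas}
We use three known results.
\begin{itemize}
\item[(K1)] An admissible datum launches a unique smooth solution of \eqref{eq:L} with Gaussian decay, which continues as long as $\|\vint v^{10}f\|_{L^\infty}$ stays bounded \cite[Theorems 1.1, 1.4, 1.5]{HST2019}. Gaussian upper and lower bounds on $[t_0/2,T]$ control all derivatives of $f$ on $[t_0,T]$ \cite{HS}.
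\item[(K2)] Nonnegative solutions of $\partial_tU+v\cdot\nabla_xU=\nabla\cdot(A\nabla U)+\mathsf b\cdot\nabla U$, with $cI\le A\le CI$ and $|\mathsf b|\le C$, satisfy the Harnack inequality \cite{GIMV}. In particular, $U$ at a point is at most $C$ times its integral over a nearby, slightly later kinetic cylinder of fixed size.
\item[(K3)] If $(\partial_t+v\cdot\nabla_x)h=\sum_{|\alpha|\le2}\partial_v^\alpha h_\alpha$ with $h,h_\alpha\in L^2_{\rm loc}$, and $\psi\in C_c^\infty(\R^3)$, then $\int h\psi\dd v\in H^{1/6}_{\rm loc}$, with the corresponding estimate \cite{DLVM}.
\end{itemize}

Given a smooth solution $f$, put $A=A[f]$, $a=a[f]$ and $\CalL=\partial_t+v\cdot\nabla_x-A:\nabla^2$. Since $\nabla\cdot A=\nabla a$ and $\Delta a=-f$, we have
\begin{equation}\label{eq:div}
A:\nabla^2h=\nabla^2:(Ah)-2\nabla\cdot(h\nabla a)-fh .
\end{equation}
Splitting the kernel at distance one gives $|\nabla a|\le C(\|f\|_{L^\infty_v}+a)$.

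As in \cite{HST2019}, we use backward stochastic characteristics. The \emph{path} from $(t_1,x,v)$ is the process $(x_t,v_t)$, with $t$ decreasing from $t_1$ to $0$, such that $\dot x_t=v_t$ and $v_t$ is a martingale in reversed time with covariation $2A\dd t$. If $\CalL h=c_hh$, then
\begin{equation}\label{eq:FK}
h(t_1,x,v)=\EE\Big[h(0,x_0,v_0)\exp\int_0^{t_1}c_h\dd t\Big].
\end{equation}
We call the line determined by $(t,x_t,v_t)$ the \emph{tangent line} at time $t$. For fixed $t_*$, its position $X(t_*)=x_t+(t_*-t)v_t$ is a martingale with covariation $2(t_*-t)^2A\dd t$.

\begin{lemma}\label{lem:mart}
Let $Z_t$ be a continuous real martingale starting at $0$, with final value $Z$ and total quadratic variation $[Z]$. Let $r,V>0$ and $0<\theta\le1$.

\Ni (a) $\PP(\sup|Z_t|\ge r,\ [Z]\le V)\le2e^{-r^2/2V}$.

\Ni (b) If $\PP([Z]\ge\theta V)\ge\frac12$ and $\EE[Z]^2\le V^2$, then $\PP(Z\le-c\sqrt{\theta V})\ge c\,\theta^{2/3}$.
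\end{lemma}
\begin{proof}
Part (a) is the exponential martingale inequality. For (b), let $Z'$ be the value of the martingale stopped when its variation reaches $\theta V$. Then $\EE Z'^2\ge\theta V/2$ and $\EE Z'^4\le C(\theta V)^2$. By the H\"older and Jensen inequalities,
\[
2\,\EE Z_-=\EE|Z|\ge\EE|Z'|\ge c\sqrt{\theta V}.
\]
On the other hand, $\frac12\EE Z_-\le(\EE Z^4)^{1/4}\,\PP(Z_-\ge\frac12\EE Z_-)^{3/4}$ and $\EE Z^4\le CV^2$.
\end{proof}

The next lemma provides the barrier. We fix $\epsilon=10^{-6}$ and write $Y=|v|^2/t+|x|^2/t^3$.

\begin{lemma}\label{lem:barrier}
Let $D$ be a positive definite matrix. There are $\delta>0$ and $\kappa\ge100$ such that, for every large $\mu$, there is a smooth function $\Gamma$ on $(0,\infty)\times\R^6$ with the following properties. First, with constants depending only on $D$,
\begin{equation}\label{eq:Gamma}
c\,e^{-CY/\mu^{10}}\le t^{6-\epsilon}(1+Y)^\kappa\,\Gamma\le Ce^{-cY/\mu^{10}} .
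\end{equation}
Second, $\CalL\Gamma\ge\frac{\epsilon}{2t}\Gamma$ at every point where either $|A-D|\le\delta$, or $Y\ge\mu^{14}$ and $0\le A\le\mu^8I$.
\end{lemma}
\begin{proof}
After a linear change of variables, which only affects constants, we may take $D=I$. Let $\delta=\epsilon/300$ and $\kappa=200/\delta$. The exponent of the Kolmogorov kernel,
\[
Q_0=\frac{|v|^2}{4t}+\frac{3|x-tv/2|^2}{t^3}\le4Y,
\]
satisfies $-(\partial_t+v\cdot\nabla_x)Q_0=|\nabla Q_0|^2$ and $\nabla^2Q_0=2I/t$. Also $-(\partial_t+v\cdot\nabla_x)Y\ge Y/2t$ and $|\nabla Y|^2\le4Y/t$. By the Cauchy--Schwarz inequality, $Q=Q_0+\delta Y$ satisfies
\[
-(\partial_t+v\cdot\nabla_x)Q\ge\frac{|\nabla Q|^2}{1+16\delta}+\frac{\delta Q}{20t},\qquad\nabla^2Q\ge\frac2tI .
\]
Define
\[
\Gamma=t^{\epsilon-6}e^{-\phi(Q)},\qquad\phi(Q)=\kappa\log\Big(1+\frac{(1-20\delta)Q}{\kappa}\Big)+\frac Q{\mu^{10}} .
\]
Then \eqref{eq:Gamma} holds. Since $-\phi''\le\phi'^2/\kappa$,
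\[
\frac{t\,\CalL\Gamma}{\Gamma}\ge\epsilon-6+\phi'\Big(\frac{10Q}\kappa+2\tr A\Big)
+t\phi'\Big(\frac{|\nabla Q|^2}{1+16\delta}-\Big(1+\frac1\kappa\Big)\phi'A\nabla Q\cdot\nabla Q\Big).
\]
The last term is nonnegative in both cases, because $\phi'\le1-19\delta$ everywhere and $\phi'\le2\mu^{-10}$ for $Y\ge\mu^{14}$. Moreover, $\phi'\ge(1-20\delta)/(1+Q/\kappa)$. So the preceding term is at least $6(1-20\delta)(1-\delta)\ge6-\epsilon/2$ in the first case, and at least $7$ in the second.
\end{proof}

From \eqref{eq:Gamma} we get $\iint\Gamma\dd x\dd v\le Ct^\epsilon$ and $\int\sup_v(|v|\Gamma)\dd x\le Ct^{\epsilon-1}$. Hence, for $\Phi\ge0$ and convolution in $(x,v)$,
\begin{equation}\label{eq:conv}
a[\Gamma(t)*\Phi]+t\,\Gamma(t)*\Phi\le Ct^\epsilon\|a[\Phi]\|_{L^\infty_{x,v}} .
\end{equation}

\section{The Beams under Free Transport}\label{sec:beams}
Let $R$ exchange the second and third coordinates. Equation \eqref{eq:L} is invariant under
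\[
\CalS f(t,x,v)=4f(4t,8Rx,2Rv).
\]
Generation $n$ of the construction will be the image under $\CalS^n$ of one model pair of beams. To work in the \emph{own units} of generation $n$ means to apply $\CalS^{-n}$. Generation $n$ acts on generation $n-1$.

All parameters are powers of one large integer $\lambda$:
\begin{gather*}
b=\lambda^2,\quad B=\lambda^{14},\quad q=\lambda^{25},\quad\mu=\lambda^{4000},\quad d=\mu^4,\quad H=\mu^6,\quad M=\mu^7,\quad L=\lambda^3M,\\
F_N=\lambda^{31}\mu^{-1},\qquad F_P=\lambda^{-20}\mu^{-1},\qquad\omega=\mu^{-100}.
\end{gather*}
The subscripts $N$ and $P$ refer to the lens and the fan. Their heights $F_N,F_P$ are chosen so that
\begin{equation}\label{eq:norm}
F_Nd^2M=qL^2,\qquad F_P\,\frac{\lambda LH}{d^3}=\lambda^{-16}.
\end{equation}
For orientation: the background will displace a particle by about $1$, the gaps between beams are of order $\lambda$, and a scattered particle is displaced by about $\lambda^{3/2}$.

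The beams travel in the direction $e_1$ along the \emph{axes}
\[
\ell_N(t)=L\big(2t-\tfrac67\big),\qquad\ell_P(t)=L\big(3t-\tfrac{20}7\big),\qquad\ell_+(t)=8\ell_N(t/4)=L\big(4t-\tfrac{48}7\big).
\]
The last is the axis of the next lens. The first two meet at $t=2$, and the last two at $t=4$. For a point $(t,x)$ and a line $X$ with velocity $v$, put
\[
\tau=|t-2|,\quad\xi=x_1-\ell_N(t),\quad\zeta=x_1-\ell_+(t),\qquad y=X(2)-\ell_N(2)e_1,\quad u=v_1-2L .
\]
For integers $k,j$ with $|dk|\le M$ and $0\le qj\le d/4$, define the \emph{rails}
\[
z_{kj}(t)=dk+qj(2-t),\qquad z^+_{kj}(t)=8z_{kj}(t/4)=8dk+2qj(8-t).
\]
For $2\le t\le5$, distinct rails $z^+_{kj}$ are at least $6q$ apart.

\begin{definition}
Let $1\le r\le5$. A line belongs to $\CalN(r)$ if, for some rail,
\begin{gather*}
\dist(y_1,d\ZZ)\le rb,\qquad|y_1|\le rH,\qquad|u|\le rd,\qquad|y_3|,|v_3|\le10rM,\\
|X_2(1)-z_{kj}(1)-10\lambda|\le r\lambda,\qquad|\ed|\le rb,\qquad\text{where }\ed=y_2-dk .
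\end{gather*}
It belongs to the larger set $\CalE(r)$ if
\[
\dist(y_1,d\ZZ),\ \dist(y_2,d\ZZ)\le rb,\qquad|u|,|v_2|\le rd,\qquad|y_1|,|y_2|,|y_3|,|v_3|\le10rM .
\]
On $\CalE(r)$ we let $\ed$ be $y_2$ minus the nearest multiple of $d$.

A line belongs to $\CalP(r)$ if, for some rail and some integers $k_1,k_2$ with $|dk_1|\le H/2$ and $|dk_2|\le M/2$,
\begin{align*}
&|y_1-dk_1|\le rL/d,&&|u-L|\le rM,\\
&|X_2(s)-dk_2-10\lambda|\le r\lambda,&&|v_2|\le10^3rM,\\
&|\ed|\le rB,&&|v_3-\dot z^+_{kj}|\le rq,
\end{align*}
where now
\[
s=2-\frac{y_1-dk_1}u,\qquad\sigma=2+\frac{2L}{2L-u},\qquad\ed=X_3(\sigma)-z^+_{kj}(\sigma).
\]
\end{definition}

We call $\ed$ the \emph{edge variable}. The lens focuses at $t=2$ on the rods $\{\xi=dk_1,\ x_2=dk_2\}$. A line of the fan passes one of these rods at time $s$, and crosses the next lens at about time $\sigma$. Indeed, along such a line,
\begin{equation}\label{eq:cross}
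\xi-dk_1=(t-s)u,\qquad\zeta=y_1+(\sigma-t)(2L-u),\qquad|s-2|\le\frac{r+1}d .
\end{equation}

Fix smooth functions of lines $\chi_N,\chi_P,\chi_*$ with values in $[0,1]$ as follows. The function $\chi_N$ equals $1$ on $\CalN(2)\cap\{\ed\le0\}$ and is supported in $\CalN(3)\cap\{\ed\le\lambda\}$. The function $\chi_P$ is chosen in the same way from $\CalP(2)$ and $\CalP(3)$. Finally, $\chi_*\ge\chi_N$ equals $1$ on all of $\CalN(2)$ and is supported in $\CalN(3)$.

\begin{lemma}\label{lem:pot}
Let $t\ge0$.

\Ni (a) The slice of $\CalE(5)$ is empty unless $\dist(\xi,d\ZZ)\le5(b+d\tau)$. Its volume is at most $CM\min\{d,b+b/\tau\}^2$, and
\[
a[F_N\One_{\CalE(5)}]\le CF_N\min\{d,b+b/\tau\}^2\log\lambda .
\]

\Ni (b) Put $\tau_*=\tau$ if $\tau\ge12/d$, and $\tau_*=\dist(\xi,d\ZZ)/L$ otherwise. Then
\[
a[F_P\One_{\CalP(5)}]\le C\,\frac{\log\lambda}{\lambda^2}\min\Big\{M,\ 1+\frac1{\tau_*}+\frac L{|\zeta|}+\frac1{|t-8|}\Big\}.
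\]
For $|t-4|\le1$, the slice of $\CalP(5)$ has volume at most $C\lambda^6L/F_P$.
\end{lemma}
\begin{proof}
(a) Since $y_1=\xi-(t-2)u$, the first claim holds, and $u$ lies in at most $C(1+\tau)$ intervals of length $10b/\tau$ within $[-5d,5d]$. The same is true of $v_2$. This gives the volume bound. For the potential, integrate first in $v_3$. The unit ball around the pole contributes at most $C$, and the rest gives the factor $\log M\approx\log\lambda$.

(b) Fix $(t,x)$. The value of $v_1$ determines $k_1$, $s$ and $\sigma$. The section of the slice at fixed $v_1$ is therefore a product $W_2(v_1)\times W_3(v_1)$.

A rail contributes to $W_3$ only if $|x_3-z^+_{kj}(t)|\le Cq(1+t)$. It then contributes an interval of length at most $10\min\{q,B/|\sigma-t|\}$. The number of such rails is at most $C\min\{d,1+1/|t-8|\}$ for $t\le9$, and at most $Ct$ for $t\ge9$. By \eqref{eq:cross}, $|\sigma-t|\ge c|\zeta|/L$ when $|\zeta|\ge2H$. As $L/H\gg q$, we obtain
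\begin{equation}\label{eq:W3}
|W_3|\le CB\min\{q/B,1+L/|\zeta|\}\,\min\{d,1+1/|t-8|\}.
\end{equation}

The set $W_2$ consists of at most $CM/d$ intervals of length $10\lambda/|s-t|$ and spacing $d/|s-t|$, cut off to $|v_2|\le CM$. By \eqref{eq:cross}, $|s-t|\ge c\tau_*$. We estimate the integral of the planar kernel $|(v_1,v_2)-(v_1',v_2')|^{-1}$ over $v_2\in W_2(v_1)$ and over $v_1$. The two intervals nearest to $v_2'$ contribute at most
\[
C\big(1+\min\{M,\lambda/\tau_*\}\big)\log\lambda .
\]
Further intervals occur only if $|s-t|\ge cd/M$, in which case $\tau_*=\tau\ge cd/M$. They contribute at most $C(\lambda/d)\log\lambda$ for each $v_1$, and $v_1$ ranges over a set of measure at most $CHL/(d^2\tau)$. The planar integral is thus at most
\[
C\,\frac{\lambda LH}{d^3}\min\{M,1+1/\tau_*\}\log\lambda .
\]
Multiply by \eqref{eq:W3} and use \eqref{eq:norm}. Where the slice is not empty, the three singular factors can be large only near $t=2$, $4$ and $8$ respectively, so their product is bounded by $C$ times their sum. For $|t-4|\le1$ the same description bounds the volume by $C(HL/d^2)(\lambda M/d)q=C\lambda^6L/F_P$.
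\end{proof}

Accordingly, we say that the lens has the \emph{focal time} $2$, and the fan has the focal times $2,4,8$. The \emph{focal zone} of a beam with axis $\ell$ at a focal time $t_*$ is
\[
\{|t-t_*|\le c_0,\quad|x-\ell(t)e_1|\le10^6M\},
\]
where $c_0$ is a small absolute constant. Outside the focal zones of a beam, its potential in Lemma~\ref{lem:pot} is at most $C\lambda^{-2}\log\lambda$.

\begin{lemma}\label{lem:sep}
Consider the focal zones of all generations, in the units of generation $n$. The only ones centered on $\ell_N$ are those of the lens and the fan of generation $n$ at $t=2$, and that of the fan of generation $n+1$ at $t=1$. The only ones centered on $\ell_P$ are those of generation $n$. If $\ell$ is either of these axes, then $|x_1-\ell(t)|\ge cL(1+t)^{3/2}$ on every focal zone not centered on $\ell$.
\end{lemma}
\begin{proof}
The centers are the points $(t,x_1)=(4^it_*,8^im_*L/7)$, where $i\in\ZZ$ and $(t_*,m_*)$ is $(2,22)$, $(4,64)$ or $(8,148)$. Such a point lies on $\ell_N$ if $14\cdot4^it_*-6=8^im_*$. The solutions are $(t_*,i)=(2,0)$ and $(4,-1)$. It lies on $\ell_P$ if $21\cdot4^it_*-20=8^im_*$, which holds exactly when $i=0$. Finally, $|x_1-\ell(t)|$ tends to $|\ell(0)|\approx L$ as $i\to-\infty$, and is comparable to $Lt^{3/2}$ as $i\to\infty$. Only finitely many zones remain, and for these we take $c_0$ small.
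\end{proof}

\section{Landau Equation with Finitely Many Generations}\label{sec:finite}
For $m\ge n_0$ and $0\le\vartheta\le1$, let $f=f^{m,\vartheta}$ be the smooth solution with datum
\begin{equation}\label{eq:data}
g_0+\Big[\sum_{n=n_0}^m\CalS^n(F_N\chi_N+F_P\chi_P)+\vartheta\,\CalS^m\big(F_N(\chi_*-\chi_N)\big)\Big]_{t=0}.
\end{equation}
The last term is a seed which disappears as $m\to\infty$. We choose first $\lambda$ large, then $T$ small, and then $n_0$ large, with $9\cdot4^{-n_0}\le T$. All constants are independent of $T,n_0,m,\vartheta$.

We split $f$ into a background and beams. List the parts of the datum in the order $g_0,P_{n_0},N_{n_0},P_{n_0+1},\dots,N_m$, with the seed included in $N_m$. Let $G_i$ solve $\CalL G_i=G_i^2$ with the $i$-th partial sum as datum, where $\CalL$ is always formed with $A[f]$. By comparison, $0\le G_{i-1}\le G_i\le f$, and the last $G_i$ is $f$. Put $g=G_0$, and give each difference $h=G_i-G_{i-1}$ the name of its datum. Then
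\[
f=g+\sum_{n=n_0}^m(N_n+P_n),\qquad\CalL h=c_hh,\qquad0\le c_h=G_i+G_{i-1}\le2G_i .
\]
The purpose of this ordering is that $c_h$ does not involve the taller generations.

We lift each beam to $x\in\R^3$, with compactly supported datum. The periodic beam is the sum of its translates, and the other translates contribute only Gaussian tails to the estimates below.

\subsection{Upper bounds}
Consider a beam $h$ in its own units, with height $F$ and axis $\ell$. Write $\CalE_h(r)=\CalE(r)$ for a lens and $\CalE_h(r)=\CalP(r)$ for a fan. For a line, let $\rho$ be the distance from $(y,v-\dot\ell e_1)$ to the ball of radius $10^4M$ in $\R^6$. Then $\rho=0$ on $\CalE_h(5)$. Take $\Gamma$ from Lemma~\ref{lem:barrier}, where $D$ is $A[g_0](0,0)$ expressed in the units of $h$. Only two matrices $D$ occur. Define
\begin{equation}\label{eq:hbar}
\bar h=\begin{cases}
2F\One_{\CalE_h(4)}+\omega\,e^{-\rho^2/(\mu^9t)},&t\le9,\\[3pt]
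C_1\,\Gamma(t-8)*\big(F\One_{\CalE_h(5)}+\omega\One_{\{\rho\le M\}}\big)(t),&t>9.
\end{cases}
\end{equation}
By \eqref{eq:Gamma}, we can choose $C_1$ independent of $\lambda$ so that the second expression dominates the first at $t=9$. The term $\omega e^{-\rho^2/(\mu^9t)}$ contributes at most $C\omega M^2$ to any potential, and we omit it when it plays no role.

\begin{proposition}\label{prop:upper}
The solution $f$ exists on $[0,T]$, every beam satisfies $h\le\bar h$, and
\[
|g-g_0|\le C_\lambda te^{-c|v|^2},\qquad a[f]\le\mu^8 .
\]
\end{proposition}
\begin{proof}
We argue by continuity in time. Suppose that the bounds on $g$ and on the beams hold up to some time. The functions $g$ and $h$ are smooth and rapidly decaying, while $\bar h$ is nondecreasing along lines up to $t=9$ and continuous afterwards. So the bounds hold slightly longer with an added error $\iota\vint v^{-4}$, where $\iota>0$ is as small as we wish. Such errors affect none of the estimates below, and we suppress them. It suffices to recover the exact bounds. Existence up to $T$ then follows from (K1).

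\step{Estimate of the coefficients}
For $t>9$, the slices of the sets in \eqref{eq:hbar} have diameter at most $CM/t$. Lemma~\ref{lem:pot} and \eqref{eq:conv} give
\[
a[\bar h]+t\bar h\le Ct^\epsilon\min\{\lambda^{-2}\log\lambda,\ M^2t^{-2}\}\le\lambda^{-3/2}t^{-\epsilon}.
\]
This is summable over generations, whose own times form a geometric sequence. At most four generations have their own time in $[1/10,9]$. For $t\le1/10$ we have $a[\bar h]\le\omega t$ unless $-3L\le x_1\le-L/2$, and these regions are disjoint for different generations. Consequently, at every $(t,x)$,
\begin{equation}\label{eq:cold}
\sum_{h:\ (t,x)\text{ is in no focal zone of }h}a[h]\le\frac1\lambda,\qquad f-g\le\frac1{\lambda t}.
\end{equation}
Both inequalities are invariant under $\CalS$. For small $T$ we have $g+a[g]\le C$. In a focal zone Lemma~\ref{lem:pot} gives $a[h]\le\lambda^{32}M$. Hence $a[f]\le\mu^8$.

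\step{Estimate of $g$}
We have
\[
\CalL(g-g_0)=(g+g_0)(g-g_0)+g_0^2-v\cdot\nabla_xg_0+A:\nabla^2g_0 .
\]
Since $A$ is bounded, comparison with $C_\lambda t\exp(C_\lambda t\vint v^2-c|v|^2)$ gives the required bound when $T$ is small.

\step{Reduction to tame paths}
Fix a beam and let $t\le9$ in its own units. Then $c_h\le C(F_N+4^{-n_0})$, so the exponential in \eqref{eq:FK} lies in $[1,2]$. Thus $h\le2F$, and Lemma~\ref{lem:mart}(a) gives
\begin{equation}\label{eq:crude}
h\le CFe^{-c\rho^2/(\mu^8t)}.
\end{equation}
This proves $h\le\bar h$ where $\rho\ge M$. Call an event \emph{negligible} if its probability is smaller than every power of $\lambda^{-1}$ as $\lambda\to\infty$. A path starting with $\rho\le M$ is \emph{tame} as long as $\rho\le2M$. We stop it if it ceases to be tame, which is a negligible event. The position and velocity of a tame path stay within $CM$ of $\ell e_1$ and $\dot\ell e_1$. By Lemma~\ref{lem:sep} and \eqref{eq:cold}, along it $a[f]\le C$, apart from the contributions of the focal zones centered on $\ell$.

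\step{Estimate along paths of a fan}
Let $N$ and $P$ be the beams of one generation. Along a tame path of $P$ we have $\dot\xi\approx L$ and $-\dot\zeta\approx L$. While $\tau\le12/d$, the variable $\xi$ changes by at most $CL/d\ll d$. So Lemma~\ref{lem:pot}(b) gives $\int a[P]\dd t\le C\lambda^{-2}\log^2\lambda$.

The velocities in $\CalE(4)$ are at distance comparable to $L$ from that of the path. By Lemma~\ref{lem:pot}(a) and \eqref{eq:norm},
\[
a[N]\le CqL\,\frac{b^2}{(b+d\tau)^2}\,\One_{\{\dist(\xi,d\ZZ)\le5(b+d\tau)\}}.
\]
Let $I=\{\tau\le d/(10L)\}$. Outside $I$ we have $d\tau\gg b$, and in each dyadic range of $\tau$ the indicator is nonzero for a time at most $C\tau^2$. The total contribution is at most $CqLb^2d^{-2}\log\lambda\le1$. During $I$ the variable $\xi$ comes near at most one multiple of $d$, so
\[
\int_Ia[N]\dd t\le Cq\int_\R\frac{b^2}{(b+|\xi|)^2}\dd\xi=Cqb=C\lambda^{27}.
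\]
In summary,
\begin{equation}\label{eq:expP}
\int a[f]\dd t\le C+\int_Ia[N]\dd t\le C\lambda^{27},\qquad\int\tau^2a[f]\dd t\le C .
\end{equation}
By Lemma~\ref{lem:mart}(a), outside a negligible event the path stays tame and any two of its tangent lines differ by
\begin{equation}\label{eq:regP}
|\Delta y|\le\lambda^{3/4},\qquad|\Delta v|\le\lambda^{-1/4}B .
\end{equation}

\step{Estimate along paths of a lens}
Let $P^-$ be the fan of the preceding generation $n+1$, or zero if $n=m$. A tame path of $N$ can meet $\CalE_{P^-}(4)$ only during $J=\{|t-1|\le C\lambda^{-3}\}$, and it does so at relative speed comparable to $L$. The volume bound in Lemma~\ref{lem:pot}(b) gives $a[P^-]\le C\lambda^6$ there. For $N$ and $P$, Lemma~\ref{lem:pot} gives, when $\tau\le c_0$,
\begin{equation}\label{eq:late}
a[f]\le\frac{C\lambda^{36}}{\mu(\tau+1/d)^2}+\frac C{\tau+1/d}.
\end{equation}
Put $t_\sharp=2-\mu^{-1/2}$. Integrating, we find
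\begin{equation}\label{eq:expN}
\int\tau^2a[f]\dd t\le C+C\int_Ja[P^-]\dd t\le C\lambda^3,
\end{equation}
as well as $\int a[f]\dd t\le\mu^4$ and $\int_0^{t_\sharp}(t-1)^2a[f]\dd t\le C$. Outside a negligible event, the path therefore stays tame and its tangent lines satisfy
\begin{equation}\label{eq:regN}
|\Delta y|\le\lambda^{7/4},\qquad|\Delta v|\le\mu^3,\qquad\text{and}\quad|\Delta X(1)|\le\lambda^{3/4}\ \text{ on }[0,t_\sharp].
\end{equation}

\step{Estimate of $h$ for $t\le9$}
Call a tame path \emph{regular} if it satisfies \eqref{eq:regP} or \eqref{eq:regN}, as appropriate. Under \eqref{eq:regP}, $s$ changes by at most $C\lambda/L$ and $\sigma$ by at most $CB/L$. Hence $X_2(s)$ changes by $o(\lambda)$ and $\ed$ by $o(B)$. So if one tangent line of a regular path lies in $\CalP(r)$, with $r\le4$, then all lie in $\CalP(r+1)$, with the same indices. For a lens the same holds for $\CalE(r)$, and on $[0,t_\sharp]$ it holds for $\CalN(r)$.

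By \eqref{eq:FK}, $h\le\omega^3$ outside $\CalE_h(4)$. Taking the geometric mean with \eqref{eq:crude} gives $h\le\bar h$. The same argument shows that
\begin{equation}\label{eq:sharp}
N(t_\sharp)\le2F_N\One_{\CalN(4)}+\omega e^{-\rho^2/(2\mu^9)}.
\end{equation}

\step{Estimate of $h$ for $t>9$}
Here $\bar h$ is a superposition of the functions $\Gamma(t-8,x-X(t),v-\dot X)$ over lines $X$ with $\rho\le M$. Consider the region where the argument of such a function has $Y\le\mu^{14}=M^2$. There $|x-\ell(t)e_1|\le CMt^{3/2}$, so by Lemma~\ref{lem:sep} the region meets no focal zone. In the original variables it lies in $\{|x|+|v|\le C_\lambda(2^{-n_0}+\sqrt T)\}$, where $A[g]$ is as close to $D$ as we wish. By \eqref{eq:cold}, $|A-D|\le\delta$ in this region.

Lemma~\ref{lem:barrier} now gives $\CalL\bar h\ge\frac\epsilon{2t}\bar h$. On the other hand, $c_h\le2f\le(2/\lambda+CT)/t\le\frac\epsilon{2t}$. The comparison principle yields $h\le\bar h$.
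\end{proof}

\subsection{Transmission along the chain}
We next record where the beams meet. We use the units of generation $n$, and write $N^+$ for the lens of generation $n-1$.

Suppose that at a time $t\in I$ a line of $\CalP(4)$ passes through a point where the slice of $\CalE(4)$ is not empty. By \eqref{eq:cross}, $|\xi-dk_1|\le d/5$. It follows that $|t-s|u\le4(b+d\tau)$, and so $|t-s|\le Cb/L$. Since $bM/L=1/\lambda$, the point satisfies
\begin{equation}\label{eq:gate1}
\tau\le6/d,\qquad|\xi-dk_1|\le5b,\qquad|x_2-dk_2-10\lambda|\le5\lambda .
\end{equation}
Every line of $\CalE(4)$ through such a point has $4\lambda\le\ed\le16\lambda$.

Now take a line of $N^+$ that lies in $\CalN(4)$ in its own units, with rail $(k,j)$. For $|t-4|\le C\lambda^{-3}$ its position satisfies
\begin{equation}\label{eq:gate2}
|\zeta|\le40H,\qquad|x_2|\le10^3M,\qquad40\lambda\le x_3-z^+_{kj}(t)\le120\lambda .
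\end{equation}
By \eqref{eq:cross}, a line of $\CalP(4)$ through such a point has $|\sigma-t|\le CH/L\ll1/q$. Since $B\ll q$, its rail is also $(k,j)$, and it has $39\lambda\le\ed\le121\lambda$.

\begin{definition}
A beam $h$ is \emph{closed} if $h\le\omega$ on $\CalE_h(4)\cap\{\ed>2\lambda\}$ for $t\le9$. A lens $N$ is \emph{$\theta$-open} if, for every $k$ and at least half of the indices $j$, we have $N(t_\sharp)\ge\theta F_N$ on the lines of $\CalN(1)$ with rail $(k,j)$ and $0\le\ed\le200\lambda$.
\end{definition}

\begin{proposition}\label{prop:off}
If $\vartheta=0$, all beams are closed.
\end{proposition}
\begin{proof}
Suppose that $N$ is closed. A regular path of $P$ that ends in the support of $\chi_P$ has its tangent lines in $\CalP(4)$. By \eqref{eq:gate1}, $a[N]\le C\omega M^2$ along it during $I$. Then \eqref{eq:expP} gives $\int a[f]\dd t\le C$. By Lemma~\ref{lem:mart}(a), it is negligible that such a path changes $\ed$ by as much as $\lambda$. Since $\ed\le\lambda$ on the support of $\chi_P$, formula \eqref{eq:FK} shows that $P$ is closed.

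If $P$ is closed, the same argument with \eqref{eq:gate2} and \eqref{eq:expN} shows that $N^+$ is closed. It also applies to $N_m$, which has no preceding fan. The result follows by induction.
\end{proof}

The opposite alternative is harder to propagate. Near its focus, a lens scatters itself strongly enough to destroy its fine velocity structure, and pointwise lower bounds are lost. We use velocity averaging to control its density up to an error that is small in the mean. The Harnack inequality then removes this error.

\begin{proposition}\label{prop:on}
There is $\theta>0$, independent of $\lambda$, such that all lenses are $\theta$-open if $\vartheta=1$.
\end{proposition}
\begin{proof}
A regular path from $\CalN(1)$ at time $t_\sharp$ ends in $\CalN(2)$, where $\chi_*=1$. So $N_m$ is $\frac12$-open. We show that if $N$ is $\theta$-open and $\lambda\ge\lambda_0(\theta)$, then $N^+$ is $c\theta^{4/9}$-open, with $c$ independent of $\theta$ and $\lambda$. It then suffices to fix $\theta\le\frac12$ with $c\theta^{4/9}\ge\theta$.

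\step{Estimate of the density at the focus}
Introduce the variables
\[
\hat t=d(t-2),\qquad\hat x=(\xi,\,x_2,\,dx_3/M),\qquad\hat v=(u/d,\,v_2/d,\,v_3/M).
\]
Let $\psi(\hat v)$ be a fixed cutoff equal to $1$ on $\CalE(4)$, and put
\[
\varrho(t,x)=\frac1{F_Nd^2M}\int N\psi\dd v .
\]
We use \eqref{eq:div}, together with $|A|+|\nabla a|\le C\mu^8=Cd^2$ and $c_N+f\le C$ for $t\ge1$. In the new variables, $N/F_N$ then solves an equation as in (K3) with all functions bounded by $C$. Let $\eta$ be a mollifier in $\hat x$ of radius $\mu^{-1/4}$. It follows that the error $E=|\varrho-\varrho*\eta|$ has mean at most $C\mu^{-1/24}$ on every unit cube in $(\hat t,\hat x)$.

Let $\varrho_0$ be the density, normalized in the same way, of the free transport of $N(t_\sharp)$. Fix $(t,x)$ with $\tau\le6/d$, and test the equation of $N$ on $[t_\sharp,t]$ against
\[
\Phi(t',x',v)=\eta\big(x-x'-(t-t')v\big),
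\]
where $\eta$ is written in the variable $x$. This function is constant along lines, and each $v$-derivative costs a factor $C\mu^{1/4}|t-t'|$. By \eqref{eq:late},
\[
\int_{t_\sharp}^t|t-t'|\sup_{\CalE(4)}\big(1+a+|\nabla a|\big)\dd t'\le C\mu^{-1/2}.
\]
Since $\int\sup_xN\dd v\le CF_Nd^2M$, identity \eqref{eq:div} gives $|\varrho*\eta-\varrho_0*\eta|\le C\mu^{-1/4}$.

Let $\Omega$ be the union, over the pairs $(k_1,k_2)$ allowed in $\CalP(r)$, of the sets \eqref{eq:gate1} restricted to $|x_3|\le9M$. The number of pairs is $K\approx HM/d^2$. At or near a point of $\Omega$, only the rails with $k=k_2$ contribute to $\varrho_0$. There are about $d/q$ of them, and each confines $v_2$ to its own interval of length comparable to $\lambda$. So \eqref{eq:sharp} gives $\varrho_0\le C\lambda/q$. If also $|\xi-dk_1|\le b/2$, then all $|u|\le d$ and $|v_3|\le10M$ are allowed in $\CalN(1)$, and the lines in question have $0\le\ed\le200\lambda$. Openness then gives $\varrho_0\ge c\theta\lambda/q$. Therefore
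\begin{equation}\label{eq:rho}
\varrho\le C\frac\lambda q+E\ \text{ on }\Omega,\qquad\varrho\ge c\theta\frac\lambda q-E\ \text{ on }\Omega\cap\{|\xi-dk_1|\le b/2\}.
\end{equation}

Fix $k$. The slabs $\Sigma_j=\{|x_3-z^+_{kj}(2)|\le5q\}$ are disjoint and lie in an interval of length $4d$. Hence, for at least half of the indices $j$,
\begin{equation}\label{eq:goodj}
\iint_{\Omega\cap\Sigma_j}E\dd x\dd t\le C\mu^{-1/24}\,K\,\frac{b\lambda q}d .
\end{equation}
We fix such a $j$ for the rest of the proof.

\step{Estimate of the error along paths}
Fix a point $(t_1,\bar x)$ satisfying \eqref{eq:gate2}, with $|t_1-4|\le\lambda^{-3}$. Let $W$ be the slice of $\CalP(1)$ there. Each pair $(k_1,k_2)$ allows intervals of length comparable to $L/d$, $\lambda$ and $q$ for $v_1$, $v_2$ and $v_3$. The constraints $|u-L|\le M$ and $|v_2|\le10^3M$ hold automatically. Thus
\begin{equation}\label{eq:W}
|W|\ge cK\,\frac{L\lambda q}d .
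\end{equation}
Let $\Xi$ be the integral along a path of the source
\[
\Psi=qL\,E\,\One_{\Omega\cap\Sigma_j}\One_{\{|x+(t_1-t)v-\bar x|\le B\}},
\]
and let $U=\EE\,\Xi$, as a function of the starting point. Then $\CalL U=\Psi$, $U(0)=0$ and $0\le U\le CqL$. By \eqref{eq:div},
\[
\|U(t)\|_{L^1_{x,v}}\le\|\Psi\|_{L^1_{t,x,v}}\le CB^3qL\iint_{\Omega\cap\Sigma_j}E .
\]
For $|t-3|\le\frac12$ the source vanishes. Near a tame path of $P$ at these times, \eqref{eq:cold} and Lemma~\ref{lem:sep} give $A\le CI$ and $|\nabla a|\le C$, and the background gives $A\ge cI$. We use $U(t_1,\bar x,v)=\EE\,U(3,x_t,v_t)|_{t=3}$ and apply (K2) at the point reached at time $3$. By \eqref{eq:regP}, for $v\in W$,
\[
U(t_1,\bar x,v)\le\omega+C\int_3^{7/2}\!\!\iint_{|v'-v|\le2B}U\dd x'\dd v'\dd t .
\]
Average over $W$ and use \eqref{eq:goodj} and \eqref{eq:W}:
\[
\frac1{|W|}\int_WU(t_1,\bar x,v)\dd v\le\omega+CB^6qb\,\mu^{-1/24}\le\lambda^{-51}.
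\]
So $\EE\,\Xi\le\lambda^{-50}$ for $v$ in a subset $W'\subset W$ of at least half the measure.

\step{Estimate of the fan from below}
Let $v\in W'$, and let $\sigma_1$ be the value of $\sigma$ on the starting line. Let $Z$ be the change of $X_3(\sigma_1)$ along the path, so that $[Z]=2\int(\sigma_1-t)^2A_{33}\dd t$.

The tangent lines of a regular path lie in $\CalP(2)$, have rail $(k,j)$, and pass within $B$ of $\bar x$ at time $t_1$. During $I$ the path therefore meets $\CalE(4)$ only inside $\Omega\cap\Sigma_j$, where $\Psi=qLE$. It spends a time comparable to $b/L$ in $\Omega$, and also in the part of $\Omega$ where $|\xi-dk_1|\le b/2$. Its velocity relative to the lens is $Le_1+O(M)$. By \eqref{eq:norm},
\[
cqL\varrho\le A_{33}[N]\le a[N]\le CqL\varrho+C\omega M^2 .
\]
Since $b\lambda=\lambda^3$, estimates \eqref{eq:rho} and \eqref{eq:expP} show that on regular paths
\[
c\theta\lambda^3-C\Xi\le[Z]\le C\lambda^3+C\Xi .
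\]
On all stopped paths, $[Z]\le C\lambda^{27}$. Hence $\EE[Z]^2\le C\lambda^6+C\lambda^{27}\EE\,\Xi\le C\lambda^6$, and $[Z]\ge c\theta\lambda^3$ with probability at least $\frac12$.

By Lemma~\ref{lem:mart}(b), with probability at least $c\theta^{2/3}$ the path is regular and $Z\le-c\theta^{1/2}\lambda^{3/2}\le-300\lambda$. On a regular path $\ed$ changes by $Z+O(qB/L)$. Such a path thus ends in $\CalP(2)\cap\{\ed\le0\}$, and \eqref{eq:FK} gives $P(t_1,\bar x,v)\ge c\theta^{2/3}F_P$. By \eqref{eq:W} and \eqref{eq:norm}, at all velocities within $CM$ of $4Le_1$,
\begin{equation}\label{eq:A33}
A_{33}[P](t_1,\bar x,\cdot)\ge c\theta^{2/3}\,\frac{F_P|W|}L\ge c\theta^{2/3}\lambda^6 .
\end{equation}

\step{Estimate of the next lens from below}
Pass to the units of $N^+$, in which $A_{33}$ becomes $A_{22}$. Start a path at time $t_\sharp$ on a line of $\CalN(1)$ with rail $(k,j)$ and $0\le\ed\le200\lambda$. Let $Z$ now be the change of $y_2$. A regular path satisfies \eqref{eq:gate2}, so \eqref{eq:A33} applies to it for a time comparable to $\lambda^{-3}$. Thus $[Z]\ge c\theta^{2/3}\lambda^3$ on regular paths, while \eqref{eq:expN} gives $[Z]\le C\lambda^3$ on all stopped paths.

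By Lemma~\ref{lem:mart}(b), with probability at least $c\theta^{4/9}$ the path is regular and $Z\le-200\lambda$. It then ends in $\CalN(2)\cap\{\ed\le0\}$. Hence $N^+(t_\sharp)\ge c\theta^{4/9}F_N$ on the starting line, as required.
\end{proof}

\section{Landau Equation with Critical Data}\label{sec:main}
We can now state and prove the main results.

\begin{theorem}\label{thm:main}
Let $g_0$ be admissible, $1\le p<3/2$ and $\varepsilon>0$. There exist $T>0$ and a datum $f_0\ge g_0$ in $L^\infty_xL^{3/2}_v$, smooth away from $(0,0)$ and equal to $g_0$ for $|x|+|v|\ge\varepsilon$, for which \eqref{eq:L} has a continuum of distinct solutions $f\in C^\infty((0,T]\times\T^3\times\R^3)$. Each has the following properties, for some constant $\Lambda$.

\Ni (a) As $t\to0$, $f(t)\to f_0$ pointwise away from $(0,0)$, and in $L^r_{x,v}$ for $1\le r<6$.

\Ni (b) On $(0,T]\times\T^3\times\R^3$,
\[
\Lambda^{-1}e^{-\Lambda|v|^2}\le f\le\Lambda\Big(1+\frac1{t+|x|^{2/3}+|v|^2}\Big)e^{-|v|^2/\Lambda},\qquad\Lambda^{-1}\vint v^{-3}I\le A[f]\le\Lambda I .
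\]

\Ni (c) $\|f\|_{L^\infty_{t,x}L^{3/2}_v}\le\Lambda$ and $\|f-g_0\|_{L^\infty_{t,x}L^p_v}\le\varepsilon$. The mass density is bounded above and below, and the energy and entropy densities are bounded.

\Ni (d) On $[0,T]$, $f$ is a distributional solution and a renormalized solution without defect measure. It satisfies the local conservation laws of mass, momentum and energy, and the entropy identity.
\end{theorem}

\begin{theorem}\label{thm:global}
(a) The data of finite entropy for which renormalized solutions of \eqref{eq:L} are not unique, even locally in time, are dense in the nonnegative cone of $L^1(\T^3\times\R^3;\vint v^2\dd x\dd v)$.

\Ni (b) Let $\mathsf M$ be a global Maxwellian and $1\le p<3/2$. There are data arbitrarily close to $\mathsf M$ in $L^\infty_xL^p_v$ that have a continuum of solutions as in Theorem~\ref{thm:main}, all of which extend classically to $0<t<\infty$ and converge to $\mathsf M$.
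\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[
f_0=g_0+\sum_{n\ge n_0}\CalS^n(F_N\chi_N+F_P\chi_P)\big|_{t=0}.
\]
The $n$-th term is supported in $\{|x|+|v|\le C_\lambda2^{-n}\}$. The terms have disjoint supports in $x$, and $\CalS$ preserves the norm of $L^\infty_xL^{3/2}_v$. So $f_0$ has the stated properties for large $n_0$.

\step{Uniform bounds}
By \eqref{eq:hbar} and \eqref{eq:Gamma}, in own units,
\[
\bar h\le C_\lambda\big(1+t^{1/2}+|x|^{1/3}+|v|\big)^{-11}e^{-c_\lambda|v|^2/(1+t)} .
\]
Applying $\CalS^n$ and summing over $n$ gives the upper bound in (b) for $f^{m,\vartheta}$. Since $a[f^{m,\vartheta}]\le\mu^8$, the function $ce^{-C_\lambda t-C|v|^2}$ is a subsolution. This gives the lower bound on $f^{m,\vartheta}$, and with it the lower bound on $A$.

Put $r=t^{1/2}+|x|^{1/3}$. For $1\le p\le3/2$ we have
\[
\|\bar h(t,x,\cdot)\|_{L^p_v}\le C_\lambda\min\{r,1/r\},
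\]
because for small $r$ only the Gaussian tail in \eqref{eq:hbar} is present. The map $\CalS^n$ multiplies the $L^p_v$ norm by $2^{n(2-3/p)}$ and replaces $r$ by $2^nr$. The sum over generations is therefore bounded when $p=3/2$. For fixed $p<3/2$ it tends to zero as $n_0\to\infty$. Together with the estimate of $g-g_0$, this gives the norm bounds in (c).

\step{Separation of the solutions}
In the units of generation $n_0$, let $O(f)$ be the mean of $f(t_\sharp)/F_N$ over the lines of $\CalN(1)$ with $3\lambda\le\ed\le200\lambda$. All rails contribute the same volume to this set. By Proposition~\ref{prop:on}, $O(f^{m,1})\ge\theta/2$.

Now let $\vartheta=0$. On these lines the lens $N_{n_0}$ is at most $\omega$ by Proposition~\ref{prop:off}, and the background is at most $C4^{-n_0}$. The lines have $v_1=2L+O(M)$, whereas every other beam has axial speed $3L$ or at most $3L/2$. By \eqref{eq:hbar} and \eqref{eq:Gamma}, all other beams together contribute at most $\omega$. Hence $O(f^{m,0})\le\theta/4$ when $n_0$ is large.

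For fixed $m$, the smooth solution $f^{m,\vartheta}$ depends continuously on $\vartheta$, by compactness and the uniqueness in (K1). So for every $o\in[\theta/4,\theta/2]$ there is $\vartheta_m$ with $O(f^{m,\vartheta_m})=o$. By the uniform bounds and (K1), a subsequence converges in $C^\infty_{\rm loc}$ for $t>0$ to a solution $f$ with $O(f)=o$. Different values of $o$ give different solutions, and the bounds above pass to the limit. The bounds on the hydrodynamic quantities follow from (b) and the $L^{3/2}_v$ estimate.

\step{The initial time}
Near any point other than $(0,0)$, the data \eqref{eq:data} coincide with the smooth function $f_0$ for large $m$, and $f^{m,\vartheta}$ and $A[f^{m,\vartheta}]$ are uniformly bounded. Quadratic barriers give a modulus of continuity at $t=0$ that does not depend on $m$. Thus $f(t)\to f_0$ away from $(0,0)$. The function $(|x|^{2/3}+|v|^2)^{-1}$ is locally in $L^r$ for $r<6$, so dominated convergence proves (a).

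For $t>0$, the function $f$ is smooth, positive and rapidly decaying, so all the identities in (d) hold classically. By (b), $A[f]f$, $f\nabla a[f]$ and $f^3$ are integrable up to $t=0$. The same is true of $A[f]\nabla f\cdot\nabla f$, because
\[
\frac{\mathrm d}{\mathrm dt}\iint f^2=-2\iint A[f]\nabla f\cdot\nabla f+\iint f^3 .
\]
By (a) and (b), the moments and the entropy are continuous at $t=0$. The identities therefore extend to $t=0$, by monotone convergence in the case of the entropy dissipation. This proves (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Admissible functions are dense in the cone, so (a) follows from Theorem~\ref{thm:main} with $p=1$.

For (b), all choices above are uniform when $g_0$ ranges over the Maxwellians near $\mathsf M$. Fix $\lambda$ and $T$ accordingly, and let $n_0\to\infty$. The function $f_0-g_0$ does not depend on $g_0$, and its moments tend to zero. We can thus choose Maxwellians $g_0\to\mathsf M$ so that $f_0$ has the mass, momentum and energy of $\mathsf M$.

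The entropy of $f_0$ relative to $\mathsf M$ tends to zero. By the entropy identity and the Csisz\'ar--Kullback inequality, $f(T)\to\mathsf M$ in $L^1$, uniformly over the family of solutions. By (K1), all derivatives of $f(T)$ are bounded uniformly in $n_0$. If $T$ was chosen small enough, then $f(T)\le C_{\lambda,T}\mathsf M^{3/4}$. Indeed, the barrier for $g$ loses arbitrarily little of the Gaussian exponent, and the beams decay like $\exp(-c_\lambda|v|^2/(4^{-n_0}+T))$.

By interpolation, $\mathsf M^{-1/2}(f(T)-\mathsf M)\to0$ in every Sobolev space with polynomial weight. Data with the moments of $\mathsf M$ that are sufficiently small in this sense launch global classical solutions \cite{Guo}, which converge to $\mathsf M$ \cite{SG}. We apply these results at time $T$, with $n_0$ large.
\end{proof}

\end{document}
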